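\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathcal Z}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Small boundaries without towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every free minimal distal action of a countably infinite amenable group on a compact metrisable space has a $\Z$-stable, classifiable crossed product. The same holds for free minimal distal extensions of finite-dimensional systems, where the base need not be free.

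We also prove a local-to-global theorem for minimal actions of arbitrary countable groups. Such an action has the small boundary property if and only if there are countably many finite-dimensional Borel sets such that each ergodic measure is concentrated on one of them. No uniformity over the measures is required. Both results come from a continuous greedy allocation, which takes the place of Rokhlin towers.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Regularity for crossed products}
The Toms--Winter conjecture is now a theorem, by the work of Evington, Hua, Schafhauser, Seth, Tikuisis and White (\cite{EHSSTW}) together with that of Thiel (\cite{Thiel}); see also \cite{OAI}. Simple separable nuclear $C^*$-algebras therefore have a single notion of regularity. It remains to decide which naturally occurring algebras have it.

The main test case is the crossed product $C(X)\rtimes G$ of a free minimal action of an amenable group. Giol and Kerr showed that this can fail to be $\Z$-stable (\cite{GK}). It is conjectured that $\Z$-stability is equivalent to the \emph{small boundary property}: $X$ has a basis of open sets whose boundaries are null for every invariant probability measure (see \cite[Chapter~1]{Gardella}).

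For finite-dimensional $X$ the conjecture is true. This follows from the work of Kerr and Szab\'o (\cite{Kerr,KS}) and the following recent theorem, which we also use.

\begin{theorem*}[{Glasner--Liu; \cite[Theorem~A]{GL}}]
Let a countably infinite amenable group act on a compact zero-dimensional space. Let $E$ and $F$ be clopen sets with $\mu(E)<\mu(F)$ for every invariant probability measure $\mu$. Then $E$ has a finite clopen partition whose members have pairwise disjoint translates in $F$.
\end{theorem*}

For infinite-dimensional $X$, the published results mostly depend on towers. When $G=\mathbb Z^d$, towers turn zero mean dimension into small boundaries (\cite{Lin99,GLT}). Elliott and Niu compute the radius of comparison for general amenable $G$, assuming the uniform Rokhlin property and a comparison property for open sets (\cite{EN}). But the uniform Rokhlin property is not known for general amenable groups, so even zero entropy is not known to give regularity.

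Our first theorem treats a classical family of zero entropy systems for all amenable groups. A factor map $\pi\colon X\to Y$ is \emph{distal} if $\inf_{g}\dist(gx,gx')>0$ whenever $x\ne x'$ and $\pi(x)=\pi(x')$. The action on $X$ is distal if this holds with $Y$ a point.

\begin{mainthm}\label{A}
Let $G\curvearrowright X$ be a free minimal action of a countably infinite amenable group on a compact metrisable space. Suppose that it is distal, or more generally a distal extension of an action on a finite-dimensional space. Then the action is almost finite. Consequently $C(X)\rtimes G$ is $\Z$-stable, has nuclear dimension at most one, and is classified by $K$-theory and traces.
\end{mainthm}

The base is not assumed to be free. So the factors in the Furstenberg tower of $X$ may be neither free nor finite-dimensional, and we cannot pull Rokhlin towers back from them.

\subsection*{A local-to-global theorem}
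Any single measure has a basis of open sets with null boundaries. The content of the small boundary property is that one basis serves all invariant measures. Our second theorem says that it is enough to serve the ergodic measures in countably many batches. Neither amenability nor freeness is needed.

\begin{mainthm}\label{B}
For a minimal action of a countable group on a compact metrisable space $X$, the following are equivalent:
\begin{enumerate}[(i)]
\item the action has the small boundary property;
\item there are countably many Borel subsets of $X$, each of finite covering dimension, such that every ergodic measure gives measure one to at least one of them;
\item there is a countable family of open sets such that, for every ergodic measure $\mu$, the members with $\mu$-null boundary form a basis.
\end{enumerate}
\end{mainthm}

For minimal actions this contains two classical sufficient conditions: finite-dimensionality of $X$ (\cite{Lin95,Szabo}), and countability of the set of ergodic measures (see \cite{SW,LW}). The word `countably' cannot be deleted from (ii), by the examples in \cite{LW,GK}. The theorem also gives permanence properties whose hypotheses need only hold almost everywhere.

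\begin{maincor}\label{C}
Let $\pi\colon X\to Y$ be a factor map between minimal actions of a countable group on compact metrisable spaces.
\begin{enumerate}[(i)]
\item Suppose that almost every fibre is finite-dimensional, for each invariant measure on $Y$. If $Y$ has the small boundary property, then so does $X$.
\item Suppose that almost every fibre is finite, for each invariant measure on $Y$. If $X$ has the small boundary property, then so does $Y$.
\end{enumerate}
\end{maincor}

\subsection*{What is not proved}
These results fall short of the conjecture above. We do not show, for general amenable groups, that either $\Z$-stability or zero mean dimension implies the small boundary property. The end of Section~\ref{S:methods} says where the method stops.

\section{Discussion of methods}\label{S:methods}

\subsection{Allocations}
Fix a small open set $U$. Give every point of an orbit one unit of mass, and let the points of the orbit which lie in $U$ collect this mass greedily, following a fixed list of group elements. The outcome depends continuously on the orbit. A unit of mass is divided between several collectors only when one of them runs out of room, and each collector runs out of room at most once. So the divided points are no more numerous than the collectors. Every other point belongs to a well-defined finite block, in which it has a well-defined position.

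This is a continuous relative of the stable allocations of \cite{HHP}. It is also a commutative analogue of Thiel's rounding argument (\cite[Section~2]{Thiel}), in which mass is compressed into a small full hereditary subalgebra and the rounding error is at most the size of that subalgebra.

\subsection{General position and patching}
If boundaries can be arranged to meet each block in at most $d$ points, then they have measure at most $(d+1)\mu(U)$. General position arguments of this kind go back to Lindenstrauss (\cite{Lin95}). With an allocation they need not be carried out equivariantly, which is why freeness is not required.

For Theorem~\ref{B} we patch countably many partial solutions, using the $k$-th only where its boundary has local density at most about $2^{-k}\e$. This follows the use of weak complemented partitions of unity in \cite{EHSSTW}. Local densities vary slowly along orbits, so the allocation rounds the resulting partition of unity to one which is nearly $\{0,1\}$-valued.

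For Theorem~\ref{A} we keep track of dynamical subequivalence in place of measure. This yields thin boundaries, through which comparison descends from a zero-dimensional extension. That last step is adapted from \cite{KS}; see also \cite{GHK} for thin sets.

The blocks of an allocation need not be F\o lner sets, whereas mean dimension controls only F\o lner windows. This is why the method does not reach the full conjecture.

\section{Preliminaries}

From now on $G$ is a countable group acting minimally on a compact metric space $X$. Unless we say otherwise $X$ is infinite, since our statements are trivial for finite spaces. Then $X$ has no isolated points and all orbits are infinite. The distance to the empty set is taken to be $1$.

\subsection{Capacity and subequivalence}
Let $M(X)$ be the set of invariant Borel probability measures. For a Borel set $E$ put $\capa(E)=\sup_{\mu\in M(X)}\mu(E)$, which is $0$ if $M(X)$ is empty.

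\begin{lemma}\label{dini}
If $C_1\supseteq C_2\supseteq\cdots$ are closed, then $\capa(C_n)\to\capa(\bigcap_nC_n)$.
\end{lemma}

\begin{proof}
Suppose $\mu_n(C_n)\ge t$ for all $n$, and let $\mu$ be a weak$^*$ cluster point of $(\mu_n)$. Then $\mu(C_m)\ge t$ for every $m$, so $\mu(\bigcap_mC_m)\ge t$.
\end{proof}

Invariant measures have no atoms. Hence there are non-empty open sets of arbitrarily small capacity.

For $E\subseteq X$ and an open set $O$, write $E\prec O$ if $E$ is covered by finitely many open sets $V_j$ which have pairwise disjoint translates $h_jV_j\subseteq O$. This relation is transitive, and is unaffected by translating either set. If $E_j\prec O_j$ for finitely many pairwise disjoint $O_j$, then $\bigcup_jE_j\prec\bigcup_jO_j$. A closed set $E\prec O$ has a closed neighbourhood $E'\prec O$.

A closed set $C$ is \emph{thin} if $C\prec O$ for every non-empty open set $O$. Thin sets have capacity zero. Closed subsets, translates and finite unions of thin sets are thin. The action has \emph{thin boundaries} if $X$ has a basis of open sets with thin boundaries.

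\subsection{Separators}
A \emph{pair} $(A,B)$ consists of two disjoint non-empty closed subsets of $X$. A \emph{separator} for it is a continuous function $f\colon X\to\mathbb R$ which is negative on $A$ and positive on $B$. We write $Z(f)$ for the zero set of $f$.

\begin{lemma}\label{approx}
\begin{enumerate}[(i)]
\item Suppose that, for every $\e>0$, every pair has a separator $f$ with $\capa(Z(f))<\e$. Then the action has the small boundary property.
\item The action has thin boundaries if and only if, for every non-empty open set $O$, every pair has a separator $f$ with $Z(f)\prec O$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) let $\mathcal C_n$ consist of the closed sets of capacity less than $1/n$. In (ii) let it consist of the closed sets $C\prec O_n$, where $(O_n)$ is a basis of non-empty open sets. In both cases $\mathcal C_n$ is closed under passing to closed subsets, and each member has a closed neighbourhood in $\mathcal C_n$.

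Start with a pair $(A_0,B_0)$. Given $(A_{n-1},B_{n-1})$, choose a separator $f_n$ for it with $Z(f_n)\in\mathcal C_n$. For small $t_n>0$ we have $\{|f_n|\le t_n\}\in\mathcal C_n$, and the sets $A_n=\{f_n\le-t_n\}$ and $B_n=\{f_n\ge t_n\}$ are neighbourhoods of $A_{n-1}$ and $B_{n-1}$. Then $V=\bigcup_nA_n$ and $\bigcup_nB_n$ are disjoint open sets containing $A_0$ and $B_0$. The boundary of $V$ misses both, so it lies in every $\mathcal C_n$. The sets $V$ obtained in this way form a basis.

For the converse in (ii), compactness gives an open set $V\supseteq A$ with thin boundary and $\overline V\cap B=\emptyset$. The function
\begin{equation}\label{signed}
x\mapsto\dist(x,V)-\dist(x,X\setminus V)
\end{equation}
is a separator for $(A,B)$ with zero set $\partial V$.
\end{proof}

The next lemma involves no dynamics.

\begin{lemma}\label{gp}
Let $(A_i,B_i)$, $i=1,\dots,r$, be pairs. Let $W_1,\dots,W_s$ be open sets such that no $\overline{W_a}$ meets both members of one of these pairs. Then there are separators $f_i$ for $(A_i,B_i)$ such that a point which lies in exactly $k\ge1$ of the sets $W_a$ lies in at most $k-1$ of the sets $Z(f_i)$.
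\end{lemma}

\begin{proof}
Let $\psi_a\ge0$ be continuous and positive exactly on $W_a$. Choose a real matrix $(\lambda_{ia})$ with $\lambda_{ia}<0$ if $\overline{W_a}$ meets $A_i$, and $\lambda_{ia}>0$ otherwise. After a small perturbation, all its square submatrices are invertible.

The set $A_i$ misses $\overline{W_a}$ when $\lambda_{ia}>0$, and $B_i$ misses $\overline{W_a}$ when $\lambda_{ia}<0$. So there is a separator $u_i$ for $(A_i,B_i)$, supported close to $A_i\cup B_i$, with $\lambda_{ia}u_i\ge0$ on $W_a$ for all $a$. Put
\[
f_i=u_i+\sum_a\lambda_{ia}\psi_a.
\]
Wherever $u_i\ne0$, the function $f_i$ has the sign of $u_i$. Thus $f_i$ is a separator, and $f_i(x)=0$ forces $\sum_a\lambda_{ia}\psi_a(x)=0$. A vector with exactly $k\ge1$ non-zero entries cannot satisfy $k$ of these equations.
\end{proof}

\section{Continuous allocations}

\subsection{The greedy construction}

\begin{lemma}\label{alloc}
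Let $U\subseteq X$ be non-empty and open. There are $g_1,\dots,g_r\in G$ and continuous functions $w_i\colon X\to[0,1]$ with $\sum_iw_i=1$ such that
\begin{enumerate}[(i)]
\item $g_ix\in U$ whenever $w_i(x)>0$;
\item the set $S=\{x: w_i(x)<1\text{ for all }i\}$ satisfies $S\prec U$.
\end{enumerate}
\end{lemma}

We call $(g_i,w_i)_{i=1}^r$ an \emph{allocation to $U$}, and $S$ its \emph{split set}.

\begin{proof}
Choose a non-empty open set $V$ with $\overline V\subseteq U$. By minimality there are $g_1,\dots,g_r$ with $X=\bigcup_ig_i^{-1}V$. Put $a_0=1$, and let $b_0\colon X\to[0,r]$ be continuous, equal to $r$ on $V$ and to $0$ off $U$. For $i=1,\dots,r$ define
\begin{align*}
w_i(x)&=\min\{a_{i-1}(x),\,b_{i-1}(g_ix)\},\\
a_i(x)&=a_{i-1}(x)-w_i(x),\\
b_i(y)&=b_{i-1}(y)-w_i(g_i^{-1}y).
\end{align*}
These functions are continuous and non-negative, $a_i$ and $b_i$ decrease with $i$, and $w_i\le1$. As $b_0$ vanishes off $U$, (i) holds. On $V$ we have $b_{i-1}\ge r-(i-1)\ge1$. So $a_i(x)=0$ whenever $g_ix\in V$. Hence $a_r=0$, that is, $\sum_iw_i=1$.

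Consider the open sets $S_i=\{w_i>0\}\cap\{a_i>0\}$. If $x\in S$ and $i$ is least with $w_i(x)>0$, then $a_i(x)=1-w_i(x)>0$. So the $S_i$ cover $S$. For $x\in S_i$ we have $w_i(x)<a_{i-1}(x)$, and therefore $w_i(x)=b_{i-1}(g_ix)$. Thus
\[
g_iS_i\subseteq\{b_{i-1}>0\}\cap\{b_i=0\}.
\]
The sets on the right are pairwise disjoint subsets of $U$. This proves (ii).
\end{proof}

Let $(A,B)$ be a pair, and let $f_i$ be a separator for $(g_iA,g_iB)$ for each $i$. Then
\begin{equation}\label{transfer}
f(x)=\sum_{i=1}^rw_i(x)f_i(g_ix)
\end{equation}
is a separator for $(A,B)$. Off the split set only one weight is non-zero, so
\begin{equation}\label{zeros}
Z(f)\subseteq S\cup\bigcup_{i=1}^rg_i^{-1}\bigl(U\cap Z(f_i)\bigr).
\end{equation}

\subsection{Measures on a finite-dimensional set}

\begin{definition}
A set $\mathcal S\subseteq M(X)$ is \emph{small} for a pair if, for every $\e>0$, the pair has a separator $f$ with $\mu(Z(f))<\e$ for all $\mu\in\mathcal S$.
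\end{definition}

\begin{proposition}\label{fd}
Let $X_0\subseteq X$ be a Borel set of finite covering dimension. Then $\{\mu\in M(X):\mu(X_0)=1\}$ is small for every pair.
\end{proposition}

\begin{proof}
Let $d\ge0$ be an upper bound for $\dim X_0$. Fix a pair $(A,B)$ and $\e>0$. Take an allocation $(g_i,w_i)$ to an open set $U$ with $(d+1)\capa(U)<\e$. Cover $X_0$ by finitely many open subsets of $X$ so that each point of $X_0$ lies in at most $d+1$ of them. We may take their diameters to be less than $\min_i\dist(g_iA,g_iB)$.

By Lemma~\ref{gp}, there are separators $f_i$ for $(g_iA,g_iB)$ with $\sum_i1_{Z(f_i)}\le d$ on $X_0$. Define $f$ by \eqref{transfer}. If $\mu(X_0)=1$, then \eqref{zeros} gives
\[
\mu(Z(f))\le\mu(U)+\int_U\sum_i1_{Z(f_i)}\,d\mu\le(d+1)\mu(U)<\e.\qedhere
\]
\end{proof}

\section{The local-to-global theorem}

\subsection{Rounding local densities}
An \emph{averaging operator} is a finite convex combination of the operators $\varphi\mapsto\varphi\circ g$, for $g\in G$.

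\begin{lemma}\label{round}
For every $\delta\in(0,1)$ there is an averaging operator $P$ with the following properties.
\begin{enumerate}[(i)]
\item For every Borel set $E$ and every $t>0$, we have $\capa(E\cap\{P1_E<t\})\le t$.
\item For every continuous $\varphi\colon X\to[0,1]$, there are a continuous $e\colon X\to[0,1]$ and a Borel set $N$ with $\capa(N)\le3\delta$ such that, for $x\notin N$, we have $e(x)\in\{0,1\}$ and
\[
P\varphi(x)<\delta\ \Longrightarrow\ e(x)=1\ \Longrightarrow\ P\varphi(x)<4\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take an allocation $(g_i,w_i)_{i=1}^r$ to an open set $U$ with $\capa(U)<\delta$, and let $S$ be its split set. Write $\tau_i\varphi=\varphi\circ g_i$ and
\[
T=\frac1{4r}\sum_{i=1}^r(2+\tau_i+\tau_i^{-1}).
\]
Choose an even $n$ with $2r/n<\delta^3$, and put $P=T^n$. For each $\mu\in M(X)$, the operator $T$ is a positive contraction on $L^2(\mu)$, and $1-T=\frac1{4r}\sum_i(1-\tau_i)^*(1-\tau_i)$.

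For (i), let $F=E\cap\{P1_E<t\}$. Then
\[
\mu(F)^2=\Bigl(\int T^{n/2}1_F\,d\mu\Bigr)^2\le\|T^{n/2}1_F\|_2^2=\int_FP1_F\,d\mu\le t\mu(F).
\]

For (ii), the inequality $(1-\lambda)\lambda^{2n}\le1/(2n)$ on $[0,1]$ gives
\[
\sum_i\|(1-\tau_i)P\varphi\|_2^2=4r\langle(1-T)T^{2n}\varphi,\varphi\rangle\le 2r/n<\delta^3.
\]
So $N_1=\{x:\max_i|P\varphi(g_ix)-P\varphi(x)|\ge\delta\}$ has capacity at most $\delta$.

Let $\theta\colon X\to[0,1]$ be continuous, equal to $1$ where $P\varphi\le2\delta$ and to $0$ where $P\varphi\ge3\delta$. Put
\[
c_i=\min\{1,(r\theta-i+1)_+\},\qquad e(x)=\sum_iw_i(x)c_i(g_ix).
\]
The sets $\{0<c_i<1\}=\{i-1<r\theta<i\}$ are pairwise disjoint. Hence the set $N_2=\bigcup_ig_i^{-1}(U\cap\{0<c_i<1\})$ has capacity at most $\delta$. Let $N=S\cup N_1\cup N_2$.

If $x\notin N$, then $w_i(x)=1$ for some $i$, and $e(x)=c_i(g_ix)\in\{0,1\}$. If $P\varphi(x)<\delta$, then $P\varphi(g_ix)<2\delta$, so $\theta(g_ix)=1$ and $e(x)=1$. If $e(x)=1$, then $\theta(g_ix)>0$, so $P\varphi(g_ix)<3\delta$ and $P\varphi(x)<4\delta$.
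\end{proof}

It matters below that $P$ is chosen before $\varphi$.

\subsection{Patching}

\begin{theorem}\label{patch}
Fix a pair $(A,B)$. Suppose that the ergodic measures are covered by countably many sets which are small for $(A,B)$. Then $M(X)$ is small for $(A,B)$.
\end{theorem}

\begin{proof}
List the given sets as $\mathcal S_1,\mathcal S_2,\dots$, with each occurring infinitely often. Fix $\e\in(0,1)$, put $\delta_k=2^{-k}\e$, and let $P_k$ be given by Lemma~\ref{round} for $\delta_k$. Choose separators $f_k$ whose zero sets $L_k$ satisfy $\mu(L_k)<\delta_k^2$ for all $\mu\in\mathcal S_k$. By Markov's inequality,
\[
\mu\{P_k1_{L_k}\ge\delta_k\}\le\delta_k,\qquad\mu\in\mathcal S_k.
\]
Each ergodic measure lies in infinitely many $\mathcal S_k$. So $C=\bigcap_k\{P_k1_{L_k}\ge\delta_k\}$ is null for every ergodic measure. By the ergodic decomposition, $\capa(C)=0$.

The continuous functions $\varphi_{k,n}=(1-n\dist(\cdot,L_k))_+$ decrease pointwise to $1_{L_k}$ as $n\to\infty$. Therefore the closed sets
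\[
C_n=\bigcap_{k\le n}\{P_k\varphi_{k,n}\ge\delta_k\}
\]
decrease to $C$. By Lemma~\ref{dini} we can fix $n$ with $\capa(C_n)<\e$.

For $k\le n$, apply Lemma~\ref{round}(ii) to $P_k$ and $\varphi_{k,n}$, obtaining $e_k$ and $N_k$. The functions
\[
\rho_k=e_k\prod_{j<k}(1-e_j)\quad(1\le k\le n),\qquad\rho_0=\prod_{j\le n}(1-e_j)
\]
form a partition of unity. So $f=\rho_0f_1+\sum_{k=1}^n\rho_kf_k$ is a separator for $(A,B)$.

Let $x\in Z(f)$ lie outside $C_n$ and outside all the $N_k$. Then every $e_k(x)$ is $0$ or $1$. At least one is $1$, since $x\notin C_n$. For the least such $k$ we have $\rho_k(x)=1$. Thus $x\in L_k$, and $P_k1_{L_k}(x)\le P_k\varphi_{k,n}(x)<4\delta_k$. We have shown that
\[
Z(f)\subseteq C_n\cup\bigcup_{k\le n}N_k\cup\bigcup_{k\le n}\bigl(L_k\cap\{P_k1_{L_k}<4\delta_k\}\bigr).
\]
Lemma~\ref{round}(i) now gives $\capa(Z(f))\le\e+\sum_k7\delta_k\le8\e$.
\end{proof}

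\begin{proof}[Proof of Theorem~\ref{B}]
Assume (i), and take a countable basis whose boundaries have capacity zero. This basis witnesses (iii). The complement of the union of its boundaries is zero-dimensional and has full measure for every $\mu\in M(X)$. This gives (ii).

Now assume (ii) or (iii). By Theorem~\ref{patch} and Lemma~\ref{approx}(i), it suffices to cover the ergodic measures by countably many sets which are small for a given pair $(A,B)$. Under (ii), this is Proposition~\ref{fd}.

Under (iii), consider the finite unions $V$ of members of the family such that $A\subseteq V$ and $\overline V\cap B=\emptyset$. There are countably many of them. By compactness of $A$, each ergodic measure lies in one of the sets $\{\mu:\mu(\partial V)=0\}$. These sets are small for $(A,B)$, as the separator \eqref{signed} shows.
\end{proof}

\subsection{Permanence}
We use two theorems of Hurewicz (\cite[Theorems~1.12.2 and~1.12.4]{Eng}). Let $\pi\colon X'\to Y'$ be a closed continuous surjection between separable metric spaces. If all fibres have at most $k$ points, then $\dim Y'\le\dim X'+k-1$. If all fibres have dimension at most $d$, then $\dim X'\le\dim Y'+d$. A factor map restricts to a closed map $\pi^{-1}(Y')\to Y'$ for every $Y'\subseteq Y$.

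\begin{proof}[Proof of Corollary~\ref{C}]
The dimension and the cardinality of $\pi^{-1}(y)$, with values in $\{0,1,\dots,\infty\}$, are invariant Borel functions of $y$. So they are almost everywhere constant for each ergodic measure on $Y$.

(i) Let $Y_0\subseteq Y$ be a zero-dimensional Borel set which has full measure for all invariant measures. Put $X_d=\pi^{-1}\{y\in Y_0:\dim\pi^{-1}(y)\le d\}$. Then $\dim X_d\le d$, and each ergodic measure on $X$ is concentrated on some $X_d$. Apply Theorem~\ref{B}.

(ii) Let $N\subseteq X$ be the union of the boundaries of a countable basis witnessing the small boundary property. Then $N$ is $\sigma$-compact and $X\setminus N$ is zero-dimensional. So the Borel set
\[
Y_k=\{y\in Y\setminus\pi(N):|\pi^{-1}(y)|=k\}
\]
has dimension at most $k-1$. Let $\nu$ be an ergodic measure on $Y$, and suppose that $\nu$-almost every fibre has $k$ points. The formula $\mu(E)=\frac1k\int|E\cap\pi^{-1}(y)|\,d\nu(y)$ defines an invariant probability measure on $X$. Since $\mu(N)=0$, we get $\nu(\pi(N))=0$, and so $\nu(Y_k)=1$. Apply Theorem~\ref{B}.
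\end{proof}

\section{Distal systems}

\subsection{A criterion for thin boundaries}

\begin{proposition}\label{crit}
Suppose that for every pair $(A,B)$ there is $d\ge0$ with the following property. For all $g_1,\dots,g_r\in G$, there are separators $f_i$ for $(g_iA,g_iB)$ and a thin set $C$ such that each point outside $C$ lies in at most $d$ of the sets $Z(f_i)$. Then the action has thin boundaries.
\end{proposition}

\begin{proof}
Fix a pair $(A,B)$, the corresponding $d$, and a non-empty open set $O$. Put $m=2+d(d+1)/2$. Every orbit meets $O$ in infinitely many points, so some non-empty open set $U$ has $m$ pairwise disjoint translates in $O$. Take an allocation $(g_i,w_i)_{i=1}^r$ to $U$, with split set $S$. Take $f_i$ and $C$ from the hypothesis, and define $f$ by \eqref{transfer}. We will cover $Z(f)$ by $m$ sets which are each $\prec U$. Then $Z(f)\prec O$, and Lemma~\ref{approx}(ii) applies.

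The first set is $S$. The second is an open neighbourhood $\Omega\prec U$ of the thin set $\bigcup_ig_i^{-1}C$.

The closed sets $L_i=Z(f_i)\setminus g_i\Omega$ miss $C$, so no $d+1$ of them have a common point. By compactness there are continuous functions $\chi_i\ge0$, with $\chi_i>0$ on $L_i$, such that at most $d$ of them are positive at each point. For non-empty $J\subseteq\{1,\dots,r\}$, consider the open set
\[
W_J=\Bigl\{\min_{j\in J}\chi_j>\max_{j\notin J}\chi_j\Bigr\},
\]
where an empty maximum is $0$. Distinct sets $J$ of the same size give disjoint sets $W_J$. Write $J(q)$ for the $q$-th smallest element of $J$. It follows that
\[
E_{p,q}=\bigcup_{|J|=p}g_{J(q)}^{-1}(U\cap W_J)\prec U,\qquad1\le q\le p\le d.
\]

Let $x\in Z(f)\setminus(S\cup\Omega)$. By \eqref{zeros}, $g_ix\in U\cap L_i$ for some $i$. The set $J=\{j:\chi_j(g_ix)>0\}$ contains $i$ and has at most $d$ elements, and $g_ix\in W_J$. So $x$ lies in one of the $d(d+1)/2$ sets $E_{p,q}$.
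\end{proof}

When $X$ is finite-dimensional, Lemma~\ref{gp} verifies the hypothesis with $d=\dim X$ and $C=\emptyset$.

\subsection{Climbing the Furstenberg tower}
A factor map $\pi\colon X\to Y$ is \emph{equicontinuous} if for every $\e>0$ there is $\delta>0$ such that
\begin{equation}\label{equi}
\pi(x)=\pi(x'),\ \dist(x,x')<\delta\quad\Longrightarrow\quad\dist(gx,gx')<\e\text{ for all }g\in G.
\end{equation}
In this subsection $Y$ may be finite, in which case all boundaries in $Y$ are empty.

\begin{lemma}\label{lift}
Let $\pi\colon X\to Y$ be equicontinuous, with $Y$ infinite. If $D\subseteq Y$ is thin, then so is $\pi^{-1}(D)$.
\end{lemma}

\begin{proof}
Let $O\subseteq X$ be non-empty and open. Choose an open ball $O'$ of some radius $\e$ such that $O$ contains the concentric ball of radius $2\e$. Take $\delta$ as in \eqref{equi}. Fix $y\in Y$, and cover $\pi^{-1}(y)$ by open $\delta$-balls centred at points $x_1,\dots,x_s\in\pi^{-1}(y)$.

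Finitely many translates of $O'$ cover $X$, so $\pi(O')$ is infinite. As $Gx_j\cap O'$ is dense in $O'$, its image under $\pi$ is infinite too. We can therefore choose $h_j\in G$ with $h_jx_j\in O'$, such that the points $h_1y,\dots,h_sy$ are distinct. By \eqref{equi}, the sets $h_j^{-1}O$ cover $\pi^{-1}(y)$.

Choose an open neighbourhood $N$ of $y$ such that these sets cover $\pi^{-1}(N)$ and the sets $h_jN$ are pairwise disjoint. The open sets $\pi^{-1}(N)\cap h_j^{-1}O$ show that $\pi^{-1}(N)\prec O$. Since $D\prec N$, we get $\pi^{-1}(D)\prec\pi^{-1}(N)\prec O$.
\end{proof}

\begin{lemma}\label{step}
Let $\pi\colon X\to Y$ be equicontinuous. If $Y$ has thin boundaries, then so does $X$.
\end{lemma}

\begin{proof}
Fix a pair $(A,B)$ in $X$, and take $\delta$ as in \eqref{equi} for $\e=\dist(A,B)$. Cover $X$ by open sets $W_0,\dots,W_d$ of diameter less than $\delta$. We verify the hypothesis of Proposition~\ref{crit} with this $d$.

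Let $g_1,\dots,g_r\in G$. By \eqref{equi}, the closed sets $\pi(\overline{W_a}\cap g_iA)$ and $\pi(\overline{W_a}\cap g_iB)$ are disjoint for all $a$ and $i$. Cover $Y$ by open sets $V_1,\dots,V_s$ with thin boundaries. Take them so small that, for all $a$ and $i$, no $\overline{V_j}$ meets both of these closed sets. The open sets $N_j=V_j\setminus\bigcup_{k<j}\overline{V_k}$ are pairwise disjoint, and they cover the complement of $D=\bigcup_j\partial V_j$. The set $C=\pi^{-1}(D)$ is thin by Lemma~\ref{lift}, or empty if $Y$ is finite.

No set $W_a\cap\pi^{-1}(N_j)$ has closure meeting both $g_iA$ and $g_iB$. Each point outside $C$ lies in at least one and at most $d+1$ of these sets. Lemma~\ref{gp} supplies the required separators.
\end{proof}

\begin{theorem}\label{distal}
Let $G$ be any countable group, and let $X\to Y$ be a distal factor map between minimal actions on compact metrisable spaces. If $Y$ has thin boundaries, for example if it is finite-dimensional, then $X$ has thin boundaries.
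\end{theorem}

\begin{proof}
We use the relative form of Furstenberg's structure theorem (\cite{Fur}; see \cite[Chapter~V]{dV}). It gives a transfinite sequence of intermediate factors $(X_\alpha)_{\alpha\le\beta}$ with $X_0=Y$ and $X_\beta=X$. Each map $X_{\alpha+1}\to X_\alpha$ is equicontinuous, and $X_\lambda=\varprojlim_{\alpha<\lambda}X_\alpha$ at limit ordinals $\lambda$. We argue by induction. Successor steps are Lemma~\ref{step}.

Let $\lambda$ be a limit ordinal, $(A,B)$ a pair in $X_\lambda$, and $O\subseteq X_\lambda$ non-empty and open. For large $\alpha<\lambda$, the images of $A$ and $B$ in $X_\alpha$ are disjoint, and $O$ contains the preimage of a non-empty open set $O_\alpha\subseteq X_\alpha$. Take a separator $f$ for these images with $Z(f)\prec O_\alpha$. Its pullback is a separator for $(A,B)$ whose zero set is $\prec O$. Now use Lemma~\ref{approx}(ii).
\end{proof}

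\subsection{The crossed product}

\begin{lemma}\label{comparison}
Suppose that $G$ is amenable and that the action has thin boundaries. Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$ for all $\mu\in M(X)$. Then $A\prec B$.
\end{lemma}

\begin{proof}
Take a countable basis with thin boundaries, and let $\mathcal B$ be the Boolean algebra of subsets of $X$ generated by its translates. Every member of $\mathcal B$ has thin boundary. Let $X'$ be the Stone space of $\mathcal B$, and write $[E]\subseteq X'$ for the clopen set corresponding to $E\in\mathcal B$.

Sending an ultrafilter to its limit defines a continuous equivariant map $\sigma\colon X'\to X$ with $\sigma^{-1}(E^\circ)\subseteq[E]\subseteq\sigma^{-1}(\overline E)$. Thin sets are null, so
\begin{equation}\label{push}
\mu'([E])=(\sigma_*\mu')(E),\qquad E\in\mathcal B,\ \mu'\in M(X').
\end{equation}

Fix $b\in B$. Choose $E_n\in\mathcal B$ decreasing to $A$. Choose $F_n\in\mathcal B$ increasing to $B\setminus\{b\}$, with $\overline{F_n}\subseteq B\setminus\{b\}$. The functions $\mu\mapsto\mu(F_n)-\mu(E_n)$ are continuous on the compact set $M(X)$, and they increase to a strictly positive limit. So one of them is strictly positive. Write $E$ and $F$ for the corresponding sets.

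By \eqref{push} and the theorem of Glasner and Liu, $E$ has a finite partition into sets $D_j\in\mathcal B$ which have pairwise disjoint translates in $F$. Hence $\bigcup_jD_j^\circ\prec F^\circ$. The thin set $\bigcup_j\partial D_j$ is subequivalent to the non-empty open set $B\setminus\overline F$. These two unions cover $A$, so $A\prec B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{distal} the action has thin boundaries, and in particular the small boundary property. By Lemma~\ref{comparison} it has dynamical comparison. A free action of a countably infinite amenable group with these two properties is almost finite (\cite[Theorem~A]{KS}). The crossed product of a free minimal almost finite action of an infinite group is $\Z$-stable (\cite[Theorem~12.4]{Kerr}).

The algebra $C(X)\rtimes G$ is also unital, simple, separable and nuclear, and it satisfies the UCT by \cite{Tu}. So it has nuclear dimension at most one by \cite{CETWW}, and it falls under the classification theorem (see \cite{CGSTW}).
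\end{proof}

\end{document}
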